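\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\one}{\mathbf 1}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\nlra}{\nleftrightarrow}
\DeclareMathOperator{\cyc}{cyc}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Poi}{Poi}

\title{The Giant Cluster of the Random-Cluster Model with $q<1$\\ on Sparse Random Graphs}
\author{Claude}
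\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the phase transition of the random-cluster model on the Erd\H{o}s--R\'enyi graph $G(n,d/n)$ for every cluster weight $0\le q<1$, the range in which the FKG inequality fails. The largest cluster has order $\log n$ below an explicit threshold, order $n^{2/3}$ at it, and linear size above it, with density given by a recursion on the Poisson tree. Above the threshold, the second largest cluster has order $\log n$ when $q>0$. At $q=0$, the arboreal gas, it has order $n^{2/3}$ throughout the supercritical phase. In particular, a uniformly random spanning forest of $G(n,d/n)$ has a giant tree if and only if $d>2$.

The proof uses log-concavity of the partition function to transfer the tree recursion to the finite graph, and a quantitative count of branch points to control the other clusters.
\end{abstract}

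\section{Introduction}

The random-cluster model is a basic example of dependent percolation. A subgraph is chosen with probability proportional to a fixed weight per edge and a weight $q$ per connected component \cite{FK,Grimmett}. It is independent percolation at $q=1$ and represents the Potts model at integer $q\ge2$. As $q\to0$ it gives the \emph{arboreal gas}, a weighted random spanning forest.

The first question about any such model is when a giant cluster appears. For $q\ge1$, the FKG inequality orders boundary conditions and parameters, and most of the theory rests on this. On sparse random and locally tree-like graphs, the Ising model is understood in detail \cite{DM10}, as is the random-cluster model with large $q$ on random regular graphs \cite{HJP}. There are free energy formulas for $q\ge2$ \cite{BBC23,CvdH}. Very recently, Bencs and Borb\'enyi proved existence and uniqueness of the giant cluster for $q>2$ in the wired phase on regular expanders of essentially large girth \cite{BB}.

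For $q<1$ these comparison tools are lost. Negative correlation of edges has been conjectured in their place \cite{GW}, and has recently been proved for adjacent edges \cite{BBC26,Purbhoo}. The cluster structure is known mainly on graphs that allow exact computation. The complete graph was treated for all $q>0$ in \cite{BGJ,LL}, and for forests in \cite{LP,MY}. Wired regular trees were treated in \cite{Haggstrom,Park}, and for forests in \cite{Easo,RX}. In both settings forests have an unusual feature: the small trees remain critical above the threshold. On the lattice, the arboreal gas does not percolate in dimension two \cite{BCHS}, and percolates at large edge weight in higher dimensions \cite{BCH}.

On sparse graphs, progress for $q<1$ has concerned the partition function. Bencs and Csikv\'ari found the growth rate of the forest polynomial on regular graphs of large girth \cite{BC}. Bencs, Borb\'enyi and Csikv\'ari then proved that the free energy converges for $0\le q\le1$ along every locally convergent sequence of bounded degree, and computed it in the regular tree-like case \cite{BBC26}. These theorems do not give the sizes of the clusters. To our knowledge, neither the threshold for a giant cluster nor its uniqueness was known on a sparse random graph for any $q<1$.

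We settle these questions for the Erd\H{o}s--R\'enyi graph. Let $p$ be the conditional probability that an edge is open, given that its endpoints are not otherwise connected. Precise statements appear in Theorems~\ref{thm:largest} and~\ref{thm:rest}.

\begin{thm}[Informal]
For every $0\le q<1$, the random-cluster model on $G(n,d/n)$ has a giant cluster if and only if $pd>1$. The giant is unique, and the probability that a vertex belongs to it is determined by a recursion on the neighborhood of that vertex. The next largest cluster has order $\log n$ if $q>0$, and order $n^{2/3}$ if $q=0$.
\end{thm}

The graph is sampled first and then held fixed. This matters: reweighting the graph by its partition function would give back the model on the complete graph, with a different threshold.

There are two obstacles. The first is that the neighborhood of a vertex is a tree, and the model on a tree with free boundary is independent percolation for every $q$. All dependence on $q$ comes from connections made far away. If $\theta_v$ is the probability that $v$ is in the giant, one expects
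\begin{equation}\label{eq:intro}
\Lambda(\theta_v)=\sum_{w\sim v}\Lambda(p\,\theta_w),
\end{equation}
where $\Lambda$ is an explicit function and the $\theta_w$ are computed with $v$ removed. This equation always has the solution zero, and without monotonicity there is no comparison argument to select another.

We add a ghost vertex, as in \cite{AB,BCHS}, which adds a constant $\eta>0$ to the right side of \eqref{eq:intro} and makes the recursion a contraction. Log-concavity of the partition function, due to Br\"and\'en and Huh \cite{BH18,BH20} and, independently, Anari, Liu, Oveis Gharan and Vinzant \cite{ALOV}, then does three things. It shows that typical vertices connect to the ghost almost independently, which validates the recursion by the cavity method \cite{BaCO,COP}. It shows that removing the ghost barely changes the edge marginals. Finally, it bounds from below the number of vertices in large clusters.

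The second obstacle is that large clusters need not form a giant. For forests, the usual sprinkling argument \cite{AKS} is unavailable, since deleting a small fraction of the edges of a tree shatters it. We observe instead that, after averaging over the graph, inserting an edge between two clusters multiplies the probability of a configuration by a factor of order $1/n$. Triples of clusters of size at least $k$ are therefore comparable with vertices having three branches of size at least $k$. As in the argument of Burton and Keane \cite{BK}, there are only $O(n/k)$ such vertices. This count gives uniqueness of the giant, and it also produces the exponent $2/3$.

\section{Main Results}

\subsection{The random-cluster model}

Fix $0\le q<1$ and $\beta>0$, and put $p:=\beta/(1+\beta)$. Let $G=(V,E)$ be a finite graph. For $\omega\subseteq E$, the components of $(V,\omega)$ are called \emph{clusters}, and the edges of $\omega$ are called \emph{open}. The \emph{cycle rank} $\cyc(\omega)$ is $|\omega|-|V|$ plus the number of clusters. With the convention $0^0=1$, define
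\[
\mu_G(\omega):=\frac{\beta^{|\omega|}q^{\cyc(\omega)}}{Z(G)},\qquad
Z(G):=\sum_{\omega\subseteq E}\beta^{|\omega|}q^{\cyc(\omega)}.
\]
For $q>0$ this is the random-cluster measure with weight $q$ per cluster and $q\beta$ per edge. For $q=0$ it is the arboreal gas. We write $\mu_G[X]$ for expectation, $u\lra v$ for connection by an open path, and $\cC(v)$ for the cluster of $v$. Summing over the state of a new edge $uv$ gives
\begin{equation}\label{eq:addedge}
\frac{Z(G+uv)}{Z(G)}=1+\beta-\beta(1-q)\,\mu_G(u\lra v)\in[1,1+\beta].
\end{equation}

Fix $d>0$. Under $\PP$ we sample $G\sim G(n,d/n)$ and then $\omega\sim\mu_G$. The clusters are listed as $\cC_1,\cC_2,\dots$ in decreasing order of size, with ties broken by smallest vertex. Put
\[
M_k:=\sum_{j\ge1}|\cC_j|\one\{|\cC_j|\ge k\},\qquad
m_k:=\sum_{j\ge2}|\cC_j|\one\{|\cC_j|\ge k\}.
\]
We write $X_n\asymp_\PP a_n$ if both $X_n/a_n$ and $a_n/X_n$ are tight, and w.h.p.\ means with probability tending to one. The positive constants $c,C$ depend only on $q,\beta,d$ and may change from line to line.

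\subsection{The wired recursion}

For $r\ge0$ and $0\le\theta<1$, let
\[
\psi(r):=\frac{e^{qr}-1}{q},\qquad
\Lambda(\theta):=\psi^{-1}\Big(\frac{\theta}{1-\theta}\Big)=\frac1q\log\frac{1-(1-q)\theta}{1-\theta}.
\]
At $q=0$ these mean $\psi(r)=r$ and $\Lambda(\theta)=\theta/(1-\theta)$.

\begin{dfn}\label{def:rec}
For a locally finite graph $G$, a vertex $v$ and $\eta\ge0$, define
\begin{equation}\label{eq:rec}
\Theta_v^{\eta,0}(G):=1,\qquad
\Lambda\big(\Theta_v^{\eta,\ell+1}(G)\big):=\eta+\sum_{w\sim v}\Lambda\big(p\,\Theta_w^{\eta,\ell}(G-v)\big).
\end{equation}
Let $(T,o)$ be the Galton--Watson tree with offspring law $\Poi(d)$. Set
\[
\Theta^\eta:=\lim_{\ell\to\infty}\Theta_o^{\eta,\ell}(T),\qquad \Theta:=\Theta^0,\qquad \zeta:=\EE\,\Theta .
\]
\end{dfn}

The limit exists by Lemma~\ref{lem:basic}. Note that $\Theta_v^{\eta,\ell}(G)$ depends only on the ball of radius $\ell$ around $v$.

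\subsection{Our results}

\begin{thm}[The largest cluster]\label{thm:largest}
Fix $0\le q<1$, $\beta>0$ and $d>0$.
\begin{enumerate}
\item If $pd<1$, then $c\log n\le|\cC_1|\le C\log n$ w.h.p.
\item If $pd=1$, then $|\cC_1|\asymp_\PP n^{2/3}$.
\item If $pd>1$, then $\zeta>0$ and $|\cC_1|/n\to\zeta$ in probability. Moreover,
\begin{equation}\label{eq:vertexwise}
\lim_{\ell\to\infty}\limsup_{n\to\infty}\frac1n\sum_{v}\EE\big|\mu_G(v\in\cC_1)-\Theta_v^{0,\ell}(G)\big|=0 .
\end{equation}
\end{enumerate}
\end{thm}

The transition is continuous, with $\zeta\sim 2(pd-1)/(2-q)$ as $p\downarrow1/d$; see Proposition~\ref{prop:onset}. The largest cluster thus behaves in the same way for all $q<1$. The other clusters do not.

\begin{thm}[The remaining clusters]\label{thm:rest}
Suppose that $pd>1$.
\begin{enumerate}
\item If $0<q<1$, then $c\log n\le|\cC_2|\le C\log n$ w.h.p.
\item If $q=0$, then $|\cC_j|\asymp_\PP n^{2/3}$ for every fixed $j\ge2$. For every sequence of integers $1\le k=o(n^{2/3})$,
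\[
m_k\asymp_\PP \frac n{\sqrt k}.
\]
\end{enumerate}
\end{thm}

\begin{remark}\label{rem:forest}
For $q=0$ and $\beta=1$, $\omega$ is uniform among all spanning forests of $G$. It has a giant tree exactly when $d>2$. The density of that tree is $\EE[\kappa/(1+\kappa)]$, where $\kappa$ is the effective conductance from $o$ to infinity in $T$ when the edges between generations $i$ and $i+1$ have conductance $2^{-i}$.
\end{remark}

Section~\ref{sec:tree} analyzes the recursion on the tree, and Section~\ref{sec:ghost} derives three estimates valid on every finite graph. In Section~\ref{sec:finite} we combine them to compute connection probabilities in $G(n,d/n)$. Section~\ref{sec:insert} contains the count of branch points. The two theorems are proved in Sections~\ref{sec:largest} and~\ref{sec:rest}.

\section{Tree weights}\label{sec:tree}

Since $\Lambda'(\theta)=(1-\theta)^{-1}(1-(1-q)\theta)^{-1}$, the function $\Lambda$ is a power series with positive coefficients,
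\begin{equation}\label{eq:series}
\Lambda(\theta)=\theta+\frac{2-q}{2}\theta^2+\cdots .
\end{equation}
In particular $p\theta<\Lambda(p\theta)<p\Lambda(\theta)$ for $0<\theta<1$. Put $L(\theta):=\log\Lambda(p\theta)$ for $0<\theta\le1$.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item The quantity $\Theta_v^{\eta,\ell}(G)$ is nonincreasing in $\ell$, and is continuous and nondecreasing in $\eta$ and $p$. Hence $\Theta^\eta\downarrow\Theta$ as $\eta\downarrow0$, and $\Theta$ is right-continuous in $p$.
\item For $x,y\in(0,1]$ we have $|x-y|\le|L(x)-L(y)|$.
\item For each $\eta>0$ there is $\rho<1$ such that, for all $x,y\in[\Lambda^{-1}(\eta),1)$,
\[
|L(x)-L(y)|\le\rho\,|\log\Lambda(x)-\log\Lambda(y)|.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The first assertion of (1) follows by induction on $\ell$. An infimum of continuous nondecreasing functions is right-continuous, which gives the second.

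Let $\varphi(x):=x\Lambda'(x)/\Lambda(x)$. Because the coefficients in \eqref{eq:series} are positive, $\varphi$ is strictly increasing and at least $1$. Thus $L'(x)=\varphi(px)/x\ge1$, proving (2). The derivative of $L$ with respect to $\log\Lambda$ is $\varphi(px)/\varphi(x)$. This ratio is continuous and less than $1$ on $[\Lambda^{-1}(\eta),1)$, and its limit at $1$ is also less than $1$. This proves (3).
\end{proof}

Letting $\ell\to\infty$ in \eqref{eq:rec} gives
\begin{equation}\label{eq:rde}
\Lambda(\Theta)=\sum_{j=1}^K\Lambda(p\,\Theta_j),
\end{equation}
where $K\sim\Poi(d)$ and the $\Theta_j$ are independent copies of $\Theta$, independent of $K$.

\begin{remark}
For $q=0$, set $t=p^{-1/2}$, $\delta=\eta/\beta$ and $\Gamma=(1-\theta)/(t(1-p\theta))$. Then \eqref{eq:rec} becomes $\Gamma=t/(t^2+K+\delta-t\sum_j\Gamma_j)$. This is the Green's function recursion for the shifted Bethe Hessian, studied on the Poisson tree for $t\ge\sqrt d$ by Dong and McKenzie \cite{DMcK}. The monotone finite-depth approximation with a positive shift, and the first moment argument below for $pd\le1$, appear there for that recursion. The supercritical phase corresponds to $t<\sqrt d$.
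\end{remark}

\begin{prop}\label{prop:threshold}
We have $\zeta>0$ if and only if $pd>1$.
\end{prop}

\begin{proof}
By \eqref{eq:rde}, $\EE\Lambda(\Theta)=d\,\EE\Lambda(p\Theta)<\infty$. If $\zeta>0$, the right side is strictly less than $pd\,\EE\Lambda(\Theta)$. Hence $pd>1$.

Conversely, give conductance $p^i$ to the edges of $T$ between generations $i$ and $i+1$. Let $\kappa^\ell$ be the effective conductance from $o$ to generation $\ell$. The series and parallel laws give
\[
\kappa^0=\infty,\qquad \kappa^{\ell+1}=\sum_{j=1}^K\frac{p\kappa_j^\ell}{1+p\kappa_j^\ell},
\]
where $\kappa_j^\ell$ is the same quantity for the $j$th subtree. If $R=\Lambda(\theta)$, then $\psi(R)\ge R$ gives $\theta\ge R/(1+R)$, and so $\Lambda(p\theta)\ge pR/(1+R)$. By induction, $\Lambda(\Theta_o^{0,\ell}(T))\ge p\kappa^\ell$. When $pd>1$, a theorem of Lyons \cite{Lyons} states that $\kappa:=\lim_\ell\kappa^\ell$ is positive almost surely on the event that $T$ is infinite. Hence $\zeta>0$.
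\end{proof}

For $q=0$ the same induction gives the equality $\Lambda(\Theta)=\beta\kappa$, which is the formula in Remark~\ref{rem:forest}.

\begin{prop}\label{prop:onset}
Fix $d>1$. As $p\downarrow1/d$, we have $\zeta\sim2(pd-1)/(2-q)$.
\end{prop}

\begin{proof}
Let $R=\Lambda(\Theta)$, $U=\Lambda(p\Theta)$, $m=\EE R>0$ and $a=(2-q)/2$. Then $m=d\,\EE U\to0$ by Lemma~\ref{lem:basic}(1) and Proposition~\ref{prop:threshold}. By \eqref{eq:series} and the boundedness of $U$,
\[
0\le U\le pR,\qquad U=pR-ap(1-p)R^2+O(R^3),\qquad U^2=p^2R^2+O(R^3).
\]
By \eqref{eq:rde}, the $i$th cumulant of $R$ is $d\,\EE U^i$. Since $dp^2\to1/d<1$, the cases $i=2,3$ give $\EE R^2=O(m^2)$ and $\EE R^3=O(m^3)$, and then $\EE R^2=m^2/(1-dp^2)+O(m^3)$. The case $i=1$ becomes
\[
pd-1=\frac{a\,dp(1-p)}{1-dp^2}\,m+O(m^2)\sim am .
\]
Finally $0\le R-\Theta\le R^2$, so $\zeta\sim m$.
\end{proof}

\section{The ghost field}\label{sec:ghost}

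In this section $G$ is any graph with $n$ vertices. We use the following result.

\begin{thm}[Br\"and\'en--Huh]\label{thm:BH}
For every finite multigraph $H$ and every $0\le q\le1$, the function
\[
(w_e)_{e\in E(H)}\longmapsto\log\sum_{\omega\subseteq E(H)}q^{\cyc(\omega)}\prod_{e\in\omega}w_e
\]
is concave on $[0,\infty)^{E(H)}$.
\end{thm}

For $q>0$ this is the consequence stated after \cite[Theorem~1]{BH18}, applied to the graphic matroid with weights $qw_e$. The case $q=0$ follows by taking a limit.

For $\eta>0$, join a new vertex $g$ to every vertex of $G$ by an edge of weight $\psi(\eta)$, while the edges of $G$ keep weight $\beta$. Let $Z^\eta(G)$ and $\mu_G^\eta$ be the resulting partition function and measure. Under $\mu^\eta_G$, connections may pass through $g$. Summing over the ghost edges gives
\begin{equation}\label{eq:ghost}
\frac{Z^\eta(G)}{Z(G)}=\mu_G\Big[\prod_j\big(1+\psi(\eta|\cC_j|)\big)\Big]\in[1,e^{\eta n}],
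\end{equation}
where we used $1+\psi(r)\le e^r$. The same bounds hold for arbitrary weights on the edges of $G$. Given the open edges of $G$, a cluster of size $k$ is joined to $g$ with odds $\psi(\eta k)$. Define
\[
\sigma_v:=\one\{v\lra g\},\qquad
\theta_v^\eta(G):=\mu_G^\eta(v\lra g),\qquad
\tau_{uv}:=\mu_G^\eta(u\lra v,\ u\nlra g).
\]
Since $k/(1+\psi(\eta k))\le1/\eta$, we have
\begin{equation}\label{eq:tau}
\theta_v^\eta(G)\ge\Lambda^{-1}(\eta),\qquad \sum_v\tau_{uv}\le\frac1\eta .
\end{equation}

We first show that the variables $\sigma_v$ are nearly independent.

\begin{lemma}\label{lem:decor}
Let $A_\eta:=(1+1/\eta)/(1-q)^2$. Under $\mu_G^\eta$, every random variable $Y$ with values in $[0,1]$ satisfies
\[
\sum_v\Cov(Y,\sigma_v)^2\le A_\eta .
\]
\end{lemma}

\begin{proof}
Add a second ghost edge of weight $s_v$ at each vertex $v$, and call the partition function $F(s)$. Opening this edge creates a cycle exactly when $\sigma_v=1$. Therefore, with $\xi_v:=1-(1-q)\sigma_v$,
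\begin{equation}\label{eq:grad}
\partial_v\log F(0)=\mu_G^\eta[\xi_v]=1-(1-q)\theta_v^\eta(G).
\end{equation}
For $u\ne v$, opening both new edges contributes the factor $\xi_u\xi_v$, unless $u\lra v$ and $u\nlra g$, in which case it contributes $q$ instead of $1$. Thus
\[
\frac{\partial_u\partial_vF(0)}{F(0)}=\mu_G^\eta[\xi_u\xi_v]-(1-q)\tau_{uv}.
\]
For $u=v$ the left side is zero and the right side is $q\,\mu_G^\eta[\xi_u]$. The Hessian of $\log F$ at $0$ is therefore
\[
(1-q)^2\Cov(\sigma)-(1-q)\tau-q\diag\big(\mu_G^\eta[\xi_v]\big).
\]
It is negative semidefinite by Theorem~\ref{thm:BH}. Since $\|\tau\|\le1/\eta$ by \eqref{eq:tau}, we get $\|\Cov(\sigma)\|\le A_\eta$. With $a_v=\Cov(Y,\sigma_v)$, Cauchy--Schwarz gives
\[
\|a\|_2^2=\Cov\Big(Y,\sum_va_v\sigma_v\Big)\le\sqrt{\Var(Y)A_\eta}\,\|a\|_2 .\qedhere
\]
\end{proof}

The next two lemmas return information to the model without a ghost.

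\begin{lemma}\label{lem:stable}
For $0<\eta\le1$,
\[
\sum_{e\in E}\big|\mu_G(e\in\omega)-\mu_G^\eta(e\in\omega)\big|\le\sqrt\eta\,(n+|E|).
\]
\end{lemma}

\begin{proof}
Let $s_e\in\{\pm1\}$ be the sign of the difference at $e$, and let $\lambda=\sqrt\eta$. Let $\widetilde Z$ and $\widetilde Z^\eta$ be the partition functions in which each $e\in E$ has weight $\beta\exp(\lambda s_e)$. Apply Jensen's inequality, then \eqref{eq:ghost}, and then the tangent inequality for the concave function in Theorem~\ref{thm:BH}:
\[
\lambda\sum_es_e\mu_G(e\in\omega)\le\log\frac{\widetilde Z}{Z}
\le\eta n+\log\frac{\widetilde Z^\eta}{Z^\eta}
\le\eta n+\sum_e\big(\exp(\lambda s_e)-1\big)\mu_G^\eta(e\in\omega).
\]
Now use $\exp(\lambda s_e)-1\le\lambda s_e+\lambda^2$ and divide by $\lambda$.
\end{proof}

\begin{lemma}\label{lem:mass}
For every $k\ge1$ and $\epsilon>0$ there are $\eta,\alpha>0$, not depending on $G$, such that
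\[
\mu_G\Big(M_k\le\sum_v\theta_v^\eta(G)-\epsilon n\Big)\le e^{-\alpha n}.
\]
\end{lemma}

\begin{proof}
Let $0<s\le1$, so that $\psi(s)\le s+s^2$. With $F$ as in Lemma~\ref{lem:decor}, we have $Z^s(G)\le F(\psi(s)\one)$. Concavity, \eqref{eq:ghost} and \eqref{eq:grad} give
\[
\log\frac{Z^s(G)}{Z(G)}\le\eta n+s^2n+sn-(1-q)s\sum_v\theta_v^\eta(G).
\]
On the other hand, $\log(1+\psi(r))$ is at least both $qr$ and $r-r^2$. Using the first bound for clusters of size at least $k$ and the second for the others,
\[
\log\prod_j\big(1+\psi(s|\cC_j|)\big)\ge sn-(1-q)sM_k-s^2kn .
\]
By \eqref{eq:ghost} and Markov's inequality, the probability in the statement is at most
\[
\exp\big(n[\eta+s^2(k+1)-(1-q)s\epsilon]\big).
\]
Choose first $s$ and then $\eta$ small enough to make the bracket negative.
\end{proof}

\section{Finite convergence}\label{sec:finite}

We now return to the random graph. We use the standard fact that $G(n,d/n)$ converges locally in probability to $T$ \cite[Chapter~2]{vdH}: if $f$ is a bounded function of a ball of fixed radius, then $n^{-1}\sum_vf(G,v)\to\EE f(T,o)$ in $L^1$.

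\begin{lemma}\label{lem:cavity}
Fix $\eta>0$ and an integer $i\ge0$. For $G\sim G(n-i,d/n)$ and a fixed vertex $v$,
\[
\Lambda\big(\theta_v^\eta(G)\big)=\eta+\sum_{w\sim v}\Lambda\big(p\,\theta_w^\eta(G-v)\big)+o_\PP(1).
\]
\end{lemma}

\begin{proof}
The degree of $v$ is tight, so we may condition on it being equal to a fixed $j$. Given $G-v$, the neighbors $w_1,\dots,w_j$ are uniform distinct vertices, which is within total variation $O(1/n)$ of an independent uniform sample.

Work under $\mu^\eta_{G-v}$, and write $\theta_a=\theta^\eta_{w_a}(G-v)$. Let $\mathcal E$ be the event that two of the $w_a$ are connected to each other but not to $g$. By \eqref{eq:tau}, $\mathcal E$ has probability $o_\PP(1)$. Apply Lemma~\ref{lem:decor} for $a=2,\dots,j$, with $Y$ the indicator of a given value of $(\sigma_{w_1},\dots,\sigma_{w_{a-1}})$. It shows that the law of $(\sigma_{w_a})_{a\le j}$ is within total variation $o_\PP(1)$ of the product of its marginals.

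Now sum over the edges at $v$. For every configuration on $G-v$ and the ghost, the resulting factor is bounded, and the part with $v\nlra g$ is at least $1$. Outside $\mathcal E$ we can compute both parts. Let $J=\sum_a\sigma_{w_a}$. Each of the $j-J$ neighbors not connected to $g$ contributes $1+\beta$. The other $J$ edges and the ghost edge at $v$ act in parallel. After dividing by $(1+\beta)^j$, the parts with $v\nlra g$ and $v\lra g$ are respectively
\[
(1-p)^J\qquad\text{and}\qquad(1-p)^J\,\frac{e^{q\eta}(1+q\beta)^J-1}{q}.
\]
Let $N_0,N_1$ be their expectations under the product law. Since $(1-p)(1+q\beta)=1-(1-q)p$,
\[
N_0=\prod_a(1-p\theta_a),\qquad N_0+qN_1=e^{q\eta}\prod_a\big(1-(1-q)p\theta_a\big).
\]
Hence $N_1/N_0=\psi(\eta+\sum_a\Lambda(p\theta_a))$ for $q>0$, and this identity extends to $q=0$ by continuity. The odds of $v\lra g$ under $\mu^\eta_G$ are $N_1/N_0+o_\PP(1)$. Applying the Lipschitz function $\psi^{-1}$ finishes the proof.
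\end{proof}

\begin{prop}\label{prop:local}
For each $\eta>0$ there are $B<\infty$ and $\rho<1$ such that, for $G\sim G(n,d/n)$ and every $\ell$,
\[
\limsup_{n\to\infty}\EE\big|\theta_v^\eta(G)-\Theta_v^{\eta,\ell}(G)\big|\le B\rho^\ell .
\]
In particular, $n^{-1}\sum_v\theta_v^\eta(G)\to\EE\Theta^\eta\ge\zeta$ in probability.
\end{prop}

\begin{proof}
Take $\rho$ from Lemma~\ref{lem:basic}(3), and let $B=L(1)-L(\Lambda^{-1}(\eta))$. We show by induction on $\ell$ that, for every fixed $i$ and $G\sim G(n-i,d/n)$,
\begin{equation}\label{eq:induct}
\big|L(\theta_v^\eta(G))-L(\Theta_v^{\eta,\ell}(G))\big|\le B\rho^\ell+o_\PP(1).
\end{equation}
Both arguments of $L$ lie in $[\Lambda^{-1}(\eta),1]$, which gives the case $\ell=0$.

Suppose \eqref{eq:induct} holds for $\ell$. The neighbors of $v$ are independent of $G-v$, and their expected number is at most $d$. By a union bound, \eqref{eq:induct} holds in $G-v$ at all of them simultaneously. For positive numbers $x_a,y_a$,
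\[
\Big|\log\Big(\eta+\sum_ax_a\Big)-\log\Big(\eta+\sum_ay_a\Big)\Big|\le\max_a|\log x_a-\log y_a| .
\]
Lemma~\ref{lem:cavity} and \eqref{eq:rec} therefore give
\[
\big|\log\Lambda(\theta_v^\eta(G))-\log\Lambda(\Theta_v^{\eta,\ell+1}(G))\big|\le B\rho^\ell+o_\PP(1),
\]
and Lemma~\ref{lem:basic}(3) completes the induction. The proposition follows from Lemma~\ref{lem:basic}(2) and local convergence.
\end{proof}

An edge of $G(n,d/n)$ joins two typical vertices of the rest of the graph. This lets us recover connection probabilities from edge marginals.

\begin{prop}\label{prop:twopoint}
For $G\sim G(n,d/n)$ and distinct fixed vertices $u,v$,
\[
\lim_{\ell\to\infty}\limsup_{n\to\infty}\EE\big|\mu_G(u\lra v)-\Theta_u^{0,\ell}(G)\Theta_v^{0,\ell}(G)\big|=0 .
\]
In particular, $n^{-2}\,\EE\sum_j|\cC_j|^2\to\zeta^2$.
\end{prop}

\begin{proof}
If $e=uv$ is an edge of $G$, then \eqref{eq:addedge} gives
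\[
\mu_G(e\in\omega)=f\big(\mu_{G-e}(u\lra v)\big),\qquad f(x):=1-\frac1{1+\beta-\beta(1-q)x}.
\]
The same identity holds for $\mu^\eta$, and $|f'|\ge c$ on $[0,1]$. Conditionally on $e\in G$, the law of $G-e$ is within total variation $d/n$ of $G(n,d/n)$. Taking expectations in Lemma~\ref{lem:stable} and using symmetry, we obtain
\[
\EE\big|\mu_G(u\lra v)-\mu_G^\eta(u\lra v)\big|\le C\sqrt\eta+o(1).
\]
Next,
\[
\mu_G^\eta(u\lra v)=\theta_u^\eta(G)\theta_v^\eta(G)+\Cov(\sigma_u,\sigma_v)+\tau_{uv}.
\]
The last two terms tend to zero in $L^1$, by symmetry, Lemma~\ref{lem:decor} and \eqref{eq:tau}. By Proposition~\ref{prop:local} and local convergence, the $\limsup_n$ in the statement is at most
\[
C\sqrt\eta+2B\rho^\ell+2\,\EE\big[\Theta_o^{\eta,\ell}(T)-\Theta_o^{0,\ell}(T)\big].
\]
Let $\ell\to\infty$ and then $\eta\downarrow0$, using Lemma~\ref{lem:basic}(1). The last assertion follows by averaging over $u$ and $v$.
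\end{proof}

\section{Edge insertion}\label{sec:insert}

Let $\nu$ be the law of $\omega$ under $\PP$, viewed as a measure on subgraphs of the complete graph.

\begin{lemma}\label{lem:insert}
For every $\omega$ and every pair $uv\notin\omega$,
\[
\frac{pd}{n}\,q^{\one\{u\lra v\}}\,\nu(\omega)\le\nu(\omega+uv)\le\frac{\beta d}{n}\,q^{\one\{u\lra v\}}\,\nu(\omega).
\]
\end{lemma}

\begin{proof}
The graph $G$ conditioned to contain $\omega$ has the law of $G\cup\omega$. Hence
\[
\nu(\omega)=\Big(\frac{\beta d}{n}\Big)^{|\omega|}q^{\cyc(\omega)}\,\EE\frac1{Z(G\cup\omega)} .
\]
By \eqref{eq:addedge}, adding $uv$ multiplies the last expectation by a factor in $[1/(1+\beta),1]$.
\end{proof}

A \emph{bridge} is an open edge whose deletion splits its cluster in two. It is a \emph{$k$-bridge} if both sides have at least $k$ vertices. A vertex is a \emph{$k$-fork} if it is incident to two bridges whose deletion splits its cluster into three parts, each with at least $k$ vertices.

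\begin{lemma}\label{lem:forks}
Every graph on $n$ vertices has at most $16n/k$ $k$-forks.
\end{lemma}

\begin{proof}
Fix a spanning tree of each cluster, and mark each vertex independently with probability $1/k$. Let $F$ be the union of the tree paths between marked vertices. The leaves of $F$ are marked, so the number of vertices of degree at least three in $F$ is at most the number of marks.

For a given $k$-fork, all three parts contain a mark with probability at least $1/8$. In that case the fork is marked or has degree at least three in $F$. Taking expectations, one eighth of the number of $k$-forks is at most $2n/k$.
\end{proof}

Let $\Sigma_k:=\sum|A||B||D|$, summed over ordered triples of distinct clusters $A,B,D$ of size at least $k$.

\begin{lemma}\label{lem:triples}
For every $k\ge1$, $\EE\Sigma_k\le Cn^3/k$.
\end{lemma}

\begin{proof}
The bridges inside a cluster form a forest, so at least half of its vertices are incident to at most two bridges. Choose a triple $A,B,D$, such a vertex $v\in A$, and vertices $x\in B$ and $y\in D$. There are at least $\Sigma_k/2$ choices.

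Adding $vx$ and $vy$ multiplies $\nu$ by at least $(pd/n)^2$. In the new configuration $v$ is a $k$-fork incident to at most four bridges. By Lemma~\ref{lem:forks}, each new configuration arises in at most $12\cdot16n/k$ ways. Thus $\frac12(pd/n)^2\,\EE\Sigma_k\le192n/k$.
\end{proof}

We next pass from three large clusters to two. Let $b_k$ be the number of $k$-bridges in $\cC_1$.

\begin{prop}\label{prop:two}
For every $k\ge1$,
\[
\EE\big[|\cC_1|\,m_k\big]\le C\Big(nk+\frac{n^2}{\sqrt k}\Big).
\]
\end{prop}

\begin{proof}
Deleting two distinct $k$-bridges $e,e'$ of $\cC_1$ leaves two outer parts of size at least $k$ and a middle part. Call the ordered pair $(e,e')$ \emph{wide} if the middle part also has size at least $k$. By Lemmas~\ref{lem:insert} and~\ref{lem:triples}, the expected number of wide pairs is at most
\[
\Big(\frac{\beta d}{n}\Big)^2\EE\sum|A||B|^2|D|\le\frac Cn\,\EE\Sigma_k\le\frac{Cn^2}{k},
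\]
where the sum is over the same triples as in $\Sigma_k$.

Fix $e$ and one of its two sides, and consider the $k$-bridges $e'$ on that side. The outer parts they cut off are nested or disjoint. If those of $e'$ and $e''$ are disjoint, then the middle part of $(e,e')$ contains the outer part of $e''$, so $(e,e')$ is wide. Hence the $e'$ for which $(e,e')$ is not wide have nested outer parts. Their middle parts have distinct sizes, so there are fewer than $k$ of them. It follows that
\[
\EE b_k^2\le2k\,\EE b_k+\frac{Cn^2}{k},\qquad\text{and so}\qquad \EE b_k\le2k+\frac{Cn}{\sqrt k}.
\]
Finally, an edge joining $\cC_1$ to another cluster of size at least $k$ becomes a $k$-bridge of the new largest cluster. Lemma~\ref{lem:insert} gives $(pd/n)\,\EE[|\cC_1|m_k]\le2\,\EE b_k$.
\end{proof}

\section{The largest cluster}\label{sec:largest}

We begin with two elementary bounds. Given $G$ and the states of all other edges, an edge of $G$ is open with probability $p$ or $q\beta/(1+q\beta)\le p$. Revealing edges one at a time shows that
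\begin{equation}\label{eq:dom}
\omega\text{ is stochastically dominated by }G(n,pd/n).
\end{equation}
Also, if $c$ is small and $k=\lceil c\log n\rceil$, then w.h.p.\ at least $n^{1/2}$ components of $G$ are trees on $k$ vertices, by the usual second moment computation \cite[Chapter~5]{Bollobas}. These components are fully open independently, each with probability $p^{k-1}\ge n^{-1/4}$. Therefore, for all values of the parameters,
\begin{equation}\label{eq:loglower}
|\cC_2|\ge c\log n\qquad\text{w.h.p.}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:largest}]
\textbf{Proof of (1).} All components of a subcritical Erd\H{o}s--R\'enyi graph have size at most $C\log n$ w.h.p.\ \cite{Bollobas}. Combine this with \eqref{eq:dom} and \eqref{eq:loglower}.

\textbf{Proof of (2).} By \eqref{eq:dom}, $|\cC(v)|$ is dominated by the total progeny of a critical binomial branching process, so $\PP(|\cC(v)|\ge k)\le C/\sqrt k$; see \cite{NP}. Hence $\PP(|\cC_1|\ge k)\le Cnk^{-3/2}$, which is the upper bound. It also gives, for $k\ge1$,
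\begin{equation}\label{eq:smallsq}
\EE\sum_j|\cC_j|^2\one\{|\cC_j|\le k\}\le Cn\sqrt k .
\end{equation}

For the lower bound, let $\lambda>0$ and
\[
X:=n^{-4/3}\sum_j|\cC_j|^2,\qquad Y:=n^{-2}\sum_j|\cC_j|^3\le X^{3/2},\qquad f:=e^{-\lambda X}.
\]
Count the triples $(x,x',y)$ such that $xx'$ is a bridge and $y$ lies on the side of $x'$. Such a triple is determined by the connected pair $x\ne y$, so there are at most $n^{4/3}X-n$ of them. Joining clusters $A$ and $B$ increases $X$ by $2|A||B|n^{-4/3}$. Since $pd=1$, Lemma~\ref{lem:insert} gives
\begin{align*}
\EE\big[f\,(n^{4/3}X-n)\big]
&\ge\frac1n\,\EE\Big[f\sum_{A\ne B}|A||B|^2\exp\big(-2\lambda|A||B|n^{-4/3}\big)\Big]\\
&\ge\EE\big[f\,(n^{4/3}X-nY-2\lambda nXY)\big].
\end{align*}
The leading terms cancel, leaving
\[
\EE e^{-\lambda X}\le\EE\big[e^{-\lambda X}X^{3/2}(1+2\lambda X)\big]\le C\lambda^{-3/2}.
\]
Thus $\PP(X\le\epsilon)\le C\epsilon^{3/2}$. With \eqref{eq:smallsq} and Markov's inequality, we get $\PP(|\cC_1|\le\epsilon^4n^{2/3})\le C\epsilon^{3/2}+C\epsilon$.

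\textbf{Proof of (3).} Proposition~\ref{prop:threshold} gives $\zeta>0$. By Lemma~\ref{lem:mass} and Proposition~\ref{prop:local}, for all fixed $k$ and $\epsilon>0$,
\begin{equation}\label{eq:Mk}
M_k\ge(\zeta-\epsilon)n\qquad\text{w.h.p.}
\end{equation}
Let $\gamma=\zeta/8$. If $M_k\ge4\gamma n$ and $|\cC_1|\le\gamma n$, then $\Sigma_k\ge24\gamma^3n^3$. By Lemma~\ref{lem:triples}, $\limsup_n\PP(|\cC_1|\le\gamma n)\le C/k$ for every $k$. Hence $|\cC_1|>\gamma n$ w.h.p. Proposition~\ref{prop:two} now gives
\[
\limsup_{n\to\infty}\PP(m_k\ge\epsilon n)\le\frac{C}{\epsilon\sqrt k}.
\]
Since $|\cC_1|\ge M_k-m_k$ and $k$ is arbitrary, \eqref{eq:Mk} shows that $|\cC_1|\ge(\zeta-2\epsilon)n$ w.h.p.

On the other hand, $n^{-2}\EE\sum_j|\cC_j|^2\to\zeta^2$ by Proposition~\ref{prop:twopoint}. Together these force $|\cC_1|/n\to\zeta$ and $|\cC_2|/n\to0$ in probability. Consequently,
\[
\frac1n\sum_v\EE\Big|\frac1n\sum_u\mu_G(u\lra v)-\zeta\,\mu_G(v\in\cC_1)\Big|\longrightarrow0 .
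\]
Averaging Proposition~\ref{prop:twopoint} over $u$ and dividing by $\zeta$ gives \eqref{eq:vertexwise}.
\end{proof}

\section{The remaining clusters}\label{sec:rest}

Throughout this section $pd>1$. The events
\[
\cG:=\{|\cC_1|\ge\zeta n/2,\ |\cC_2|<\zeta n/4\},\qquad \cH:=\{|\cC_1|\ge\zeta n/4\}
\]
hold w.h.p., by the preceding proof.

\subsection{Positive cluster weight}

When $q>0$, the giant contains enough cycles to survive the deletion of a few edges.

\begin{lemma}\label{lem:cycles}
If $q>0$, there is $\delta\in(0,1)$ such that $\cyc(\omega)\ge\delta n$ w.h.p.
\end{lemma}

\begin{proof}
Let $I(\omega)$ be the number of isolated vertices. Since isolated vertices of $G$ are isolated in $\omega$, we have $I\ge e^{-d}n/2$ w.h.p. For $0<\delta\le e^{-d}/4$, define
\[
\mathcal A_i:=\cH\cap\big\{\cyc(\omega)\le\delta n+2i,\ I(\omega)\ge e^{-d}n/2-i\big\}.
\]
Let $0\le i\le\delta n$ and $\omega\in\mathcal A_i$. Join an isolated vertex $v$ to three vertices of $\cC_1$. There are at least $cn^4$ ways to do so. Each gives a configuration $\omega'\in\mathcal A_{i+1}$, with $\nu(\omega')\ge q^2(pd/n)^3\nu(\omega)$.

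In $\omega'$, the vertex $v$ has degree three and is incident to no bridge. After deleting all bridges and then all isolated vertices from $\omega'$, every degree is at least two and $\sum_x(\deg x-2)\le2\cyc(\omega')$. Hence $\omega'$ arises in at most $2\cyc(\omega')\le8\delta n$ ways, for large $n$. It follows that $\PP(\mathcal A_i)\le C\delta\,\PP(\mathcal A_{i+1})$, with $C$ independent of $\delta$. Choose $\delta$ with $C\delta\le1/2$ and iterate to get $\PP(\mathcal A_0)\le2^{-\delta n}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rest}(1)]
The lower bound is \eqref{eq:loglower}. For the upper bound, color each open edge red independently with probability $\epsilon=\delta/(2d)$, and blue otherwise. W.h.p.\ there are at most $\delta n/2$ red edges, so the blue graph has cycle rank at least $\delta n/2$.

We claim that the largest blue component $D$ has size at least $\gamma n$ w.h.p., for some constant $\gamma>0$. Let $\alpha=\delta/4$. For $s\le n/(2d)$, the expected number of $s$-sets spanning more than $(1+\alpha)s$ edges of $G$ is at most $(C(s/n)^\alpha)^s$. For small $\gamma$, w.h.p.\ there is no such set with $s\le\gamma n$. Also, $G$ has only $o_\PP(n)$ vertex-disjoint cycles, because it has $O_\PP(1)$ cycles of each fixed length. A subgraph of $G$ whose components all have size at most $\gamma n$ therefore has cycle rank at most $\alpha n+o_\PP(n)$. This proves the claim.

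Condition on the blue edges, and on all red edges that do not join $D$ to its complement. This determines $D$ and the components of $\omega$ restricted to the complement of $D$. By Lemma~\ref{lem:insert}, each pair between $D$ and its complement is a red edge with odds at least $\epsilon qpd/n$, given the states of all other pairs. So if $|D|\ge\gamma n$, a component $A$ in the complement has no edge to $D$ with conditional probability at most
\[
(1+\epsilon qpd/n)^{-|A||D|}\le e^{-c|A|}.
\]
By a union bound, w.h.p.\ every cluster other than the one containing $D$ has size at most $C\log n$.
\end{proof}

\subsection{Forests}

Now let $q=0$, so that every open edge is a bridge. Proposition~\ref{prop:two} gives
\begin{equation}\label{eq:upper}
\EE[m_k;\cH]\le C\Big(k+\frac n{\sqrt k}\Big),\qquad \EE[|\cC_2|;\cH]\le Cn^{2/3},
\end{equation}
where the second bound uses $|\cC_2|\le k+m_k$ with $k=\lceil n^{2/3}\rceil$. These are the upper bounds in Theorem~\ref{thm:rest}(2).

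For $1\le N\le n^{2/3}$, define
\[
\chi_N:=\sum_{j\ge2}|\cC_j|^2e^{-|\cC_j|/N}\le\sum_{k\ge1}m_ke^{-k/N}.
\]
Summing \eqref{eq:upper} gives
\begin{equation}\label{eq:chi}
\EE[\chi_N;\cH]\le C(N^2+n\sqrt N)\le Cn\sqrt N .
\end{equation}

The lower bounds come from cutting pieces off the giant. Suppose that $\omega\in\cG$ and $e$ is an edge of $\cC_1$. Then one side of $e$ is $\cC_1(\omega-e)$, and $\omega-e\in\cH$. Call the other side $S_e$, and let $y_e$ be the endpoint of $e$ in $\cC_1(\omega-e)$. By Lemma~\ref{lem:insert}, for every $f\ge0$,
\begin{equation}\label{eq:cut}
\EE\Big[\sum_{e\in\cC_1}f(\omega-e,S_e,y_e);\cG\Big]
\le\frac{\beta d}{n}\,\EE\Big[\sum_{j\ge2}|\cC_j|\sum_{y\in\cC_1}f(\omega,\cC_j,y);\cH\Big].
\end{equation}
The function $f$ may also depend on randomness independent of $\omega$.

\begin{lemma}\label{lem:bridges}
Fix $0<\epsilon<\zeta/4$. Uniformly for $1\le k\le\epsilon^8n^{2/3}$,
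\[
\PP\Big(b_k<\frac{\epsilon^3n}{2\sqrt k}\Big)\le C\epsilon+o(1).
\]
\end{lemma}

\begin{proof}
Let $N=k/\epsilon^4\le n^{2/3}$, and mark each vertex independently with probability $1-e^{-1/N}$. Call a set marked if it contains a marked vertex. Let $\St(\omega)$ be the vertex set of the smallest subtree of $\cC_1$ containing all marked vertices of $\cC_1$. We first show that this subtree is large.

On $\cG$, the side $\cC_1(\omega-e)$ is marked for every edge $e$ of $\cC_1$, except with probability at most $n\exp(-\zeta n/(4N))=o(1)$. In that case, each component of $\cC_1\setminus\St(\omega)$ is an unmarked set $S_e$ with $y_e\in\St(\omega)=\St(\omega-e)$. Let $x=\epsilon n/\sqrt N$. If $|\St(\omega)|\le x$, then these components have total size at least $\zeta n/4$. Apply \eqref{eq:cut} with
\[
f(\omega,S,y)=|S|\,\one\{S\text{ unmarked},\ y\in\St(\omega),\ |\St(\omega)|\le x\}.
\]
On the right side at most $x$ values of $y$ contribute, and $\cC_j$ is unmarked with probability $e^{-|\cC_j|/N}$. By \eqref{eq:chi},
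\[
\frac{\zeta n}{4}\big(\PP(|\St|\le x)-o(1)\big)\le\frac{\beta dx}{n}\,\EE[\chi_N;\cH]\le C\epsilon n .
\]
Thus $|\St|>x$ with probability at least $1-C\epsilon-o(1)$.

An edge $e$ of the subtree is a $k$-bridge unless $S_e$ is a marked set of size less than $k$. A set $S$ is marked with probability at most $|S|/N$. By \eqref{eq:cut} and \eqref{eq:chi}, the expected number of these exceptional edges on $\cG$ is at most
\[
\frac CN\,\EE[\chi_k;\cH]\le\frac{Cn\sqrt k}{N}=C\epsilon x .
\]
So there are at most $x/3$ of them, except with probability $C\epsilon+o(1)$. Since $x\to\infty$, we conclude that $b_k\ge x/2=\epsilon^3n/(2\sqrt k)$ with the stated probability.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rest}(2)]
Only the lower bounds remain. Fix $j\ge1$, and take $\epsilon$ and $k$ as in Lemma~\ref{lem:bridges}. Put $z=\epsilon^4n/\sqrt k$ and
\[
\mathcal A:=\Big\{\sum_{i>j}|\cC_i|\one\{|\cC_i|\ge k\}\le z\Big\}.
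\]
Suppose that $\omega\in\mathcal A\cap\cG$ and $e$ is a $k$-bridge of $\cC_1$. The clusters of $\omega-e$ other than the largest are $S_e$ and the $\cC_i(\omega)$ with $i\ge2$. Hence $m_k(\omega-e)\le z+j|\cC_2(\omega-e)|$. Apply \eqref{eq:cut} with
\[
f(\omega,S,y)=\one\{|S|\ge k,\ m_k(\omega)\le z+j|\cC_2(\omega)|\}.
\]
Together with \eqref{eq:upper} and $k\le\epsilon^8n^{2/3}$, this gives
\[
\EE[b_k;\mathcal A\cap\cG]\le\beta d\,\EE\big[z+j|\cC_2|;\cH\big]\le C(z+jn^{2/3})\le\frac{Cj\epsilon^4n}{\sqrt k}.
\]
Comparing with Lemma~\ref{lem:bridges}, we obtain $\PP(\mathcal A)\le Cj\epsilon+o(1)$.

Taking $j=1$ shows that $m_k>\epsilon^4n/\sqrt k$ with probability at least $1-C\epsilon-o(1)$ whenever $k=o(n^{2/3})$. Taking $k=\lfloor\epsilon^8n^{2/3}\rfloor$ shows that $|\cC_{j+1}|\ge k$ with probability at least $1-Cj\epsilon-o(1)$. Since $\epsilon$ is arbitrary, both lower bounds follow.
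\end{proof}

\end{document}
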